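\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,enumerate}

\def\RR{{\mathbb R}}
\def\Sphere{{\mathbb S}}
\def\eps{\varepsilon}
\def\cP{{\mathcal P}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}

\newtheorem{thm}{\sc Theorem\rm}
\newtheorem{proposition}{\sc Proposition\rm}[section]
\newtheorem{lemma}[proposition]{\sc Lemma\rm}
\newtheorem{corollary}[proposition]{\sc Corollary\rm}
\newtheorem{remark}[proposition]{\sc Remark\rm}
\numberwithin{equation}{section}

\def\bproof{\noindent{\bf Proof.\;}}
\def\eproof{\hfill$\square$\medskip}
\def\step#1{\medskip\noindent\underline{Step #1:}}

\begin{document}

\title{The Ginzburg-Landau approximation of the harmonic map flow need not converge to Struwe's solution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Ginzburg-Landau approximation of the harmonic map flow between round two-spheres, for a fixed smooth initial map, as the penalization parameter $\eps$ tends to zero. It converges to the smooth flow until the first singular time. We answer in the negative the question of whether it must converge to Struwe's solution afterwards. In our example the error is $O(\eps^2)$ before a first singularity and at least almost $\eps^{1/2}$ after it. This error prevents the collapse of a second bubble, which then expands again. The proof rests on the algebraic relation satisfied by the normal component of the approximation, and on the sign of the drift that this component induces in the tangential equation.
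\end{abstract}

\section{Introduction}

The harmonic map flow from a surface can become singular in finite time \cite{CDY}, and there are two standard ways of continuing it. Struwe \cite{St} discards the bubbles that form and restarts the flow from the weak limit. Chen \cite{Ch} and Chen and Struwe \cite{CS} replace the constraint by a Ginzburg-Landau penalty, solve the resulting semilinear system for all time, and pass to the limit; see also \cite{RSK,Sh}. The two procedures agree as long as the flow is smooth. It is natural to ask whether they always agree.

Freire \cite{Fr} proved that Struwe's solution is the only weak solution with non-increasing energy. This does not settle the matter. Although the Ginzburg-Landau energy decreases, part of it may be stored in bubbles that are invisible in the limit and may be released later. Weak solutions with such ``reverse bubbles'' were constructed by Topping \cite{To} and by Bertsch, Dal Passo and van der Hout \cite{BDH}, but not as Ginzburg-Landau limits. The compactness theory of Lin and Wang \cite{LW} and of Harpes \cite{Ha} does not identify the limit. The same difficulty appears for nematic flows, where one has convergence up to the first singular time \cite{Ho} and subsequential convergence to some weak solution afterwards \cite{Ko}. To our knowledge the question has remained open.

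There is a good reason to expect a positive answer. Relaxing the constraint lowers the energy of a bubble of size $\lambda\gg\eps$ by an amount of order $\eps^2/\lambda^2$. The penalized flow therefore shrinks bubbles, with an additional speed of roughly $\eps^2/\lambda^3$. We show that the answer is nevertheless negative, already for the standard penalty and maps between round two-spheres. The shrinking effect itself is the cause.

Our main tool comes from the work of Nguyen and Zarnescu \cite{NZ} on Landau-de Gennes minimizers, which builds on that of Bethuel, Brezis and H\'elein \cite{BBH}. One splits the map into its projection onto the limit manifold and a normal part. The projection solves the limit equation up to a corrector. The normal part obeys a maximum principle with a large absorption term, and so is given to leading order by an algebraic expression in the gradient of the projection. In \cite{NZ} this yields the first order term of the expansion around a smooth limit. We apply it inside a collapsing bubble, where it gives the corrector a sign.

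The following heuristic, which ignores logarithms and is not used in the proofs, explains the example. Place a bubble at each pole. Let the first collapse like $(T_1-t)^{K+1}$ with $K$ large. It spends a long time at sizes close to $\eps^{1/2}$, where the additional speed is comparable to its size. The resulting error is almost $\eps^{1/2}$, has a sign, and diffuses to the other pole. Let the second bubble collapse later, like $(T_2-t)^2$. An error $\delta$ of the right sign changes its size to about $(T_2-t)^2+\delta$. The penalty destroys this bubble only if $\eps^2\delta^{-3}\delta^{1/2}\gtrsim\delta$, that is, if $\delta\lesssim\eps^{4/7}$. Since $1/2<4/7$, the bubble survives.

These collapse rates were predicted by van den Berg, Hulshof and King \cite{BHK}. Rapha\"el and Schweyer \cite{RS} constructed them for one bubble in the plane, with much finer asymptotics than ours. We need two such singularities in one solution, so we give an independent construction. It uses the Bogomolny derivative as the unknown, as in \cite{GNT}, and topological shooting in self-similar variables, as in \cite{HV,MZ}. The use of barriers for the corotational flow goes back to \cite{CDY}. Re-expansion after a near collapse was studied formally in \cite{BW}, for perturbations of the initial map.

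Section \ref{Statements} contains the statements and Section \ref{Prelim} the corotational equations. The normal component is studied in Section \ref{Normal}. In Section \ref{Flow} we construct the initial map. Sections \ref{First} and \ref{Second} follow the approximation through the first and the second singularity.

\section{Notations and main results}\label{Statements}

Let $\Sigma={\mathbb C}\cup\{\infty\}$ carry the round metric $(1+|z|^2)^{-2}|dz|^2$. Its radius is $1/2$, which is immaterial by scaling. Put $O_1=0$ and $O_2=\infty$. Given a smooth map $u_0:\Sigma\to\Sphere^2\subset\RR^3$, let $u$ be Struwe's solution of
\begin{equation}
\partial_tu=\Delta_\Sigma u+|\nabla u|^2u,\qquad u(0)=u_0.
\label{HM}
\end{equation}
Thus $u$ is smooth except at finitely many points of space-time, and at each singular time it restarts from its weak $H^1$ limit \cite{St}. Let $u_\eps$ be the global smooth solution of
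\begin{equation}
\partial_tu_\eps=\Delta_\Sigma u_\eps+\frac1{\eps^2}(1-|u_\eps|^2)u_\eps,\qquad u_\eps(0)=u_0.
\label{GL}
\end{equation}
It satisfies $|u_\eps|\le1$ and $\frac{d}{dt}E_\eps=-\int_\Sigma|\partial_tu_\eps|^2$, where
\[
E_\eps(t)=\int_\Sigma e_\eps,\qquad e_\eps=\frac12|\nabla u_\eps|^2+\frac1{4\eps^2}(1-|u_\eps|^2)^2.
\]
We write $E(u_0)=E_\eps(0)$, and denote third components by $u^3$ and $u_\eps^3$.

\begin{thm}\label{Main1}
There exist a smooth map $u_0:\Sigma\to\Sphere^2$, times $0<T_1<T_2<T_3$ and constants $c,\eps_0>0$ with the following properties.
\begin{enumerate}[(i)]
\item Struwe's solution is singular exactly at $(O_1,T_1)$ and $(O_2,T_2)$, and $u^3\ge\frac12$ on $\Sigma$ for $t>T_2$.
\item For all $0<\eps<\eps_0$ and $T_2<t\le T_3$,
\[
u_\eps^3(\cdot,t)\le0\quad\text{in the ball with centre $O_2$ and radius } c\,(t-T_2)^{10/3}.
\]
\end{enumerate}
In particular, there is no sequence $\eps_k\to0$ along which $u_{\eps_k}$ converges to $u$, even weakly in $L^2(\Sigma\times(0,T_3))$.
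\end{thm}

The main step is to measure the loss of accuracy at the first singular time.

\begin{thm}\label{Main2}
Let $0<\nu\le1/400$. The map $u_0$ in Theorem \ref{Main1} can be chosen so that, for each fixed $t$ and all small $\eps$,
\begin{align*}
|u_\eps-u|&\le C(t)\,\eps^2&&\text{on $\Sigma$, if } t<T_1,\\
|u_\eps-u|&\ge c(t)\,\eps^{\frac12+10\nu}&&\text{on the equator $\{|z|=1\}$, if } T_1<t<T_2,
\end{align*}
where $c(t)>0$.
\end{thm}

\begin{remark}
\rm (a) Every subsequential limit of $u_\eps$ is a weak solution of \eqref{HM}, by \cite{Ch}. By \cite{Fr} and Theorem \ref{Main1}, its Dirichlet energy fails to be non-increasing.

(b) The same example works for every target $\Sphere^N\supset\Sphere^2$.

(c) Our initial map is finely tuned. We make no claim about generic data, nor about the uniqueness of the limit of $u_\eps$.
\end{remark}

\section{Preliminaries}\label{Prelim}

Let $D_1=\{|z|\le1\}$ and $D_2=\{|z|\ge1\}$. We use the radial coordinate $r=|z|$ in $D_1$ and $r=1/|z|$ in $D_2$, and set
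\[
a=(1+r^2)^2,\qquad f=\frac r{1+r^2}.
\]
Then $\Delta_\Sigma=a\Delta$, where $\Delta$ is the flat Laplacian. A map is corotational if it has the form $(w_1(|z|)z/|z|,w_2(|z|))$ with $w_1,w_2$ real. Both flows preserve this class. Where $\rho=|u_\eps|$ is positive we write
\[
u_\eps=\rho\,v,\qquad v=\Big(\frac z{|z|}\sin\Psi,\ \cos\Psi\Big),\qquad b=\frac{2\rho_r}\rho.
\]
The tangential part of \eqref{GL} is
\begin{equation}
\Psi_t=\Delta_\Sigma\Psi-\frac{\sin2\Psi}{2f^2}+ab\,\Psi_r,
\label{Angle}
\end{equation}
and \eqref{HM} is the same equation with $b=0$. When both flows are present, the quantities belonging to $u_\eps$ carry the subscript $\eps$. Along any arc of a meridian on which $\rho>0$,
\begin{equation}
2\pi\int\rho^2\,|\sin\Psi|\,|d\Psi|\le E_\eps.
\label{Bog}
\end{equation}

Initially we will have $\Psi(O_1)=-\pi$ and $\Psi(O_2)=\pi$. Accordingly, set $\psi=\pi+\Psi$ in $D_1$ and $\psi=\pi-\Psi$ in $D_2$. Where $0<\psi<2\pi$, define
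\[
\Lambda=r\cot\frac\psi2,\qquad \lambda(t)=\Lambda(0,t),
\]
\begin{equation}
q=(1+r^2)\Big(\psi_r-\frac{\sin\psi}r\Big)=-\frac{2r(1+r^2)\Lambda_r}{r^2+\Lambda^2}.
\label{qDef}
\end{equation}
For the bubble $\psi=2\arctan(r/\lambda)$ we have $\Lambda\equiv\lambda$ and $q\equiv0$. Thus $\Lambda$ is a local measure of the size of the bubble.

\begin{lemma}
Equation \eqref{Angle} is equivalent to
\begin{equation}
\cP[\Lambda]+\frac br(\Lambda-r\Lambda_r)=0,
\label{LamEq}
\end{equation}
where
\[
\cP[\Lambda]=\frac{\Lambda_t}a-\Lambda_{rr}+\frac{\Lambda_r}r-\cG(\Lambda,\Lambda_r),\qquad
\cG(x,p)=\frac{4x^2}{r^2+x^2}\,\frac pr-\frac{2xp^2}{r^2+x^2}.
\]
If $b=0$, then $a^{-1}q_t=\Delta q-Vq$ with
\begin{equation}
V=\frac{2(1+\cos\psi)}{r^2}+\frac{q\sin\psi}{r(1+r^2)}-\frac{4\cos\psi}{1+r^2}\ \ge\ -4-q^2.
\label{VDef}
\end{equation}
If moreover $\lambda>0$, then $\dot\lambda=-2\lambda^2\lim_{r\to0}q/r^2$.
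\end{lemma}

\bproof Let a prime denote the derivative in arclength from the pole. Then $q=\psi'-f^{-1}\sin\psi$, and \eqref{Angle} reads
\[
\psi_t=q'+f^{-1}(f'+\cos\psi)\,q+ab\,\psi_r.
\]
Multiplying by $-(r^2+\Lambda^2)/(2ra)$ gives \eqref{LamEq}. For $b=0$, apply $(\cdot)'-f^{-1}\cos\psi$ and use $f''=-4f$, $f'^2+4f^2=1$ and $f'=(1-r^2)/(1+r^2)$. This gives the equation for $q$. The lower bound on $V$ follows from $2(1+\cos\psi)\ge\sin^2\psi$. Finally, $\cP[\Lambda]=\Lambda_t-4\Lambda_{rr}$ at $r=0$ when $\lambda>0$.
\eproof

We will use the small energy estimate of \cite{CS}, and its analogue for \eqref{HM} from \cite{St}, in the following form.

\begin{lemma}\label{SmallE}
There are $\eta_0\in(0,1)$ and $C$, independent of $\eps$, with the following property. If $\delta\le\eta_0$ and $\int_{B_\delta(x)}e_\eps\le\eta_0$ at all times in $[t-\delta^2,t]$, then $e_\eps\le C\delta^{-2}$ in $B_{\delta/2}(x)\times[t-\delta^2/4,t]$.
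\end{lemma}

\section{Estimates for the normal component}\label{Normal}

The goal of this section is to find the size of the drift $b$, and its sign inside a bubble. Put $n=\eps^{-2}(1-\rho)$. Then \eqref{GL} splits into
\begin{align}
v_t-\Delta_\Sigma v&=|\nabla v|^2v+2\nabla\log\rho\cdot\nabla v,\label{Tang}\\
\eps^2(n_t-\Delta_\Sigma n)+\rho(1+\rho)\,n&=\rho\,|\nabla v|^2.\label{Norm}
\end{align}
We begin with the parabolic counterpart of the estimates in \cite{BBH,NZ}; compare also \cite{Ha}.

\begin{proposition}\label{Slave}
Let $\eps\le\delta\le1/4$. Assume that $\rho\ge1/2$ and $|\nabla v|\le C_1/\delta$ in $B_\delta(x)\times[t-\delta^2,t]$. Then, in $B_{\delta/2}(x)\times[t-\delta^2/4,t]$,
\[
\delta^j|\nabla^jv|+\delta^{j+2}|\nabla^jn|\le C(C_1,j),\qquad \big|2n-|\nabla v|^2\big|\le C(C_1)\,\eps^2\delta^{-4}.
\]
The first estimate also holds for cylinders truncated at $t=0$, with constants depending on $u_0$.
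\end{proposition}

\bproof Rescale so that $\delta=1$. We may assume that $\eps$ is small, and we shrink the cylinder slightly at each step. Comparison with exponentials shows that
\begin{equation}
\eps^2(\partial_t-\Delta_\Sigma)w+\tfrac12w\le M
\quad\Longrightarrow\quad w\le2M+Ce^{-c/\eps}\sup|w|
\label{Screen}
\end{equation}
in a smaller cylinder, for any $M\ge0$. As $0\le n\le\eps^{-2}$, \eqref{Norm} and \eqref{Screen} give $n\le C$.

Suppose that $n$ is bounded together with $j$ spatial derivatives, and $v$ together with $j+1$. By \eqref{Norm}, $(\partial_t-\Delta_\Sigma)\nabla^j\rho$ is bounded, so $\nabla^{j+1}\rho$ is bounded in a parabolic H\"older norm. By \eqref{Tang} the same is true of $\nabla^{j+1}v$, and Schauder estimates then bound $\nabla^{j+2}v$. Hence $Y=\nabla^{j+1}n$ is $O(\eps^{-2})$ and satisfies
\[
\eps^2(\partial_t-\Delta_\Sigma)Y+(2+O(\eps^2))Y=O(1).
\]
Applying \eqref{Screen} to $|Y|$ completes the induction. Since $n=0$ at $t=0$, the argument also works up to the initial time.

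Finally, $\partial_t|\nabla v|^2$ is bounded by \eqref{Tang}. So $Y=2n-|\nabla v|^2$ satisfies $\eps^2(\partial_t-\Delta_\Sigma)Y+2Y=O(\eps^2)$, and we use \eqref{Screen} once more.
\eproof

\begin{corollary}\label{Size}
Let $u_0$ be corotational with $E(u_0)\le10\pi$.
\begin{enumerate}[(a)]
\item There is a universal constant $C_0$ such that $e_\eps\le C_0\delta^{-2}$, where $\delta=\min(r,\sqrt t)$. If $\delta\ge C_0\eps$, then
\[
1-\rho\le C_0\eps^2\delta^{-2},\qquad|b|\le C_0\eps^2\delta^{-3},\qquad|\nabla^jv|\le C(j)\,\delta^{-j}.
\]
\item Let $t\ge t_0>0$ and $\eps^{3/4}\le\mu\le1$, with $\eps$ small. Assume that $\rho\ge1/2$ and $|\psi_\eps|\le C_1r/\mu$ in $D_2$ during $[t-\min(\mu^2,t_0/2),t]$. Then, in $D_2$ at time $t$, with $C=C(C_1,t_0)$,
\[
|\nabla v|\le C\mu^{-1},\qquad 1-\rho\le C\eps^2\mu^{-2},\qquad|b|\le C\eps^2r\,(r^2+\mu^2)^{-2}.
\]
\item If $u$ is smooth on $[0,t']$, then $1-\rho\le C\eps^2$ and $|\Psi_\eps-\Psi|\le C\eps^2f$ on $[0,t']$ for small $\eps$, with $C=C(u_0,t')$.
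\end{enumerate}
\end{corollary}

\bproof (a) A ball of radius $c\delta$ centred at radius $r$ has at least $1/(Cc)$ disjoint rotated copies. Its energy is thus at most $\eta_0$ if $c$ is small. Apply Lemma \ref{SmallE}, and then Proposition \ref{Slave}.

(b) By (a), $|b|\le C/r$. Gradient estimates for \eqref{Angle} on cylinders of size comparable to $r$ give $|\partial_r\psi_\eps|\le C/\mu$, and so $|\nabla v|\le C/\mu$. Use Proposition \ref{Slave} for $r\le c\mu$, noting that $|n_r|\le Cr\sup|\nabla^2n|$ because $n$ is radial. Use (a) for $r\ge c\mu$.

(c) As long as $\rho\ge1/2$ and $|\nabla v|\le1+\sup|\nabla u|$, Proposition \ref{Slave} gives $1-\rho\le C\eps^2$, $|b|\le C\eps^2f$ and $|\nabla^2v|\le C$. Then $w=\Psi_\eps-\Psi$ satisfies
\[
w_t=(\Delta_\Sigma-f^{-2})w+O(|w|+\eps^2f).
\]
As $(\Delta_\Sigma-f^{-2})f=-8f$, the maximum principle gives $|w|\le C\eps^2e^{Ct}f$. By interpolation $|\nabla(v-u)|\le C\eps$, so the assumed bounds persist up to $t'$.
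\eproof

\begin{proposition}\label{Sign}
For every $R>0$ there is $\eta\in(0,1)$ with the following property. Let $u_0$ be corotational with $E(u_0)\le8\pi+\eta$. Assume that, at some time $t\le1$,
\begin{enumerate}[(i)]
\item $E_\eps(t)\ge8\pi-\eta$, \ $\rho\ge1/2$ in $D_1$, and $\rho\ge1-\eta$ in $D_2$;
\item $\Psi_\eps(O_1)=-\pi$ and $\Psi_\eps(O_2)=\pi$;
\item in $D_1$, $\psi_\eps(r_1)\ge\pi/2$ for some $r_1\in[\eps,\eta\sqrt t]$.
\end{enumerate}
Then $\rho\ge3/4$ in $D_1$ at time $t$. Moreover, at all points of $D_1$ where $\psi_\eps\le2\arctan R$, including the pole, we have $0<\Lambda_\eps<\infty$ and
\begin{equation}
\frac br\ge\frac{16\,\eps^2\Lambda_\eps^2}{(r^2+\Lambda_\eps^2)^3}.
\label{bSign}
\end{equation}
\end{proposition}

\bproof Consider a sequence of counterexamples with $\eta\to0$. Let $\delta$ be the radius of the disc about $O_1$ that carries energy $\eta_0/2$ at time $t$. By \eqref{Bog} and (iii), $\delta\le r_1$. As $e_\eps\le C\eps^{-2}$, we also have $\delta\ge c\eps$. Rescale parabolically by $\delta$ about $(O_1,t)$, and let $y=r/\delta$.

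We have $\int_0^t\int_\Sigma|\partial_tu_\eps|^2\le2\eta$. By the local energy identity, the energy localized by a fixed cut-off varies by $O(\sqrt\eta)$ during one unit of rescaled time. Lemma \ref{SmallE} near the origin and Corollary \ref{Size}(a) elsewhere thus bound the rescaled energy density on a fixed backward time interval. By Proposition \ref{Slave} if $\eps/\delta\to0$, and by standard estimates otherwise, a subsequence converges with all spatial derivatives. The limit is a non-constant, time-independent map of finite energy on $\RR^2$.

If $\eps/\delta$ has a positive limit, this map solves the Ginzburg-Landau system. The Pohozaev identity forces it to have modulus one, and hence to be constant. Therefore $\eps/\delta\to0$, and the limit is a corotational harmonic map, $\psi=\pm2\arctan(y/l)$ for some $l>0$.

By Corollary \ref{Size}(a) and (i), $\rho\to1$ uniformly on $\Sigma$. By \eqref{Bog} and (ii), the function $\int_0^{\Psi_\eps}|\sin|$ has increment $4$ and total variation $4+o(1)$ along a meridian. It is thus non-decreasing up to $o(1)$. Consequently the sign above is $+$, and $y$ is bounded on $\{\psi_\eps\le2\arctan R\}$. On bounded sets of $y$ we have $\Lambda_\eps/\delta\to l$. Also $\delta^2n\to4l^2(y^2+l^2)^{-2}$ in $C^2$, by Proposition \ref{Slave}. Hence
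\[
\frac{\delta^4}{\eps^2}\,\frac br\to\frac{32\,l^2}{(y^2+l^2)^3}
\]
uniformly on such sets. The conclusions therefore hold along the subsequence, a contradiction.
\eproof

\section{A flow with two degenerate singularities}\label{Flow}

In this section $b=0$. We prove:

\begin{proposition}\label{Exist}
Let $K\ge1$ be an integer and $\eta\in(0,1)$. There is a smooth corotational $u_0$ with $E(u_0)\le8\pi+\eta$, whose angle equals $-\pi$ at $O_1$, $0$ on the equator and $\pi$ at $O_2$, and lies in $(-\pi,\pi)$ off the poles, such that the following holds. Struwe's solution is singular exactly at $(O_1,T_1)$ and $(O_2,T_2)$, where $T_1<T_2\le\eta$, and $|\Psi|\le1$ for $t>T_2$. With $K_1=K$, $K_2=1$ and $\tau=T_i-t>0$, we have in $D_i$, for some $\sigma>0$,
\begin{gather}
c\,\tau^{K_i+5/4}\le\lambda\le\tau^{K_i+3/4},\qquad0<-\dot\lambda\le C\lambda/\tau,\label{Rate}\\
0\le-\Lambda_r\le C\,r\,\frac\lambda\tau\,\log\Big(2+\frac r\lambda\Big)\quad\text{for } r\le\sigma\sqrt\tau.\label{Core}
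\end{gather}
In $D_1$ we have $\lambda=0$ for $t\ge T_1$. Finally, for all $t<T_2$,
\begin{gather}
|\Lambda_r|\le r\quad\text{in $D_1$ and $D_2$},\label{Lip}\\
\Lambda\ge c_*r^5-C(T_2-t)\quad\text{in } D_2\cap\{r\le1/4\},\ \text{ with } c_*>0.\label{Profile}
\end{gather}
\end{proposition}

We first work in one hemisphere $D$, with an integer $K\ge1$, a small amplitude $\alpha$, a small final time $T$, and $\tau=T-t$. Fix a cut-off $\chi$ with values in $[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$.

Near the bubble, $V$ is close to $V_0=4r^{-2}-4(r^2+\lambda^2)^{-1}$. With $y=r/\lambda$, the function
\[
\omega(y)=\frac{1+y^2}{2y^2}\log(1+y^2)-\frac12
\]
satisfies $(\Delta-V_0)\omega=0$. The quotient $\omega/y^2$ is decreasing, with value $1/4$ at the origin, and $\omega=\log y+O(1)$ at infinity.

Away from the bubble, $q$ nearly solves the heat equation. Let $s=\log(T/\tau)$ and, for $\xi\in\RR^2$,
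\[
\tilde q(\xi,s)=\chi(\tau^{1/4}|\xi|)\,q(\sqrt\tau\,|\xi|,t).
\]
Norms and scalar products refer to the measure $(4\pi)^{-1}e^{-|\xi|^2/4}d\xi$. The Laguerre polynomials $\phi_j=L_j(|\xi|^2/4)$ form an orthonormal basis of the radial functions. They satisfy $\phi_j(0)=1$ and $(\Delta-\frac12\xi\cdot\nabla)\phi_j=-j\phi_j$. Write
\[
\tilde q=\sum_{j=0}^Kc_j\phi_j+q^\perp,\qquad A=c_K,\qquad\ell=-\log(A\sqrt\tau).
\]
For a small constant $\theta$, the unstable coordinates are
\[
\beta_j=\frac{c_j}{\theta A}\quad(0\le j<K),\qquad\beta_K=\log_2\frac{2(K+1)\,\ell\lambda}{A\tau}.
\]

For $p\in[-2,2]^{K+1}$, put $\ell_0=-\log(\alpha T^{K+1/2})$ and $\lambda_0=2^{p_K}\alpha T^{K+1}/(2(K+1)\ell_0)$. We take the initial profile
\begin{equation}
\Lambda(r,0)=\chi(r)\Big[\lambda_0-\int_0^r\frac{x^2+\lambda_0^2}{2x}\,q^*(x)\,dx\Big],
\label{Data}
\end{equation}
where
\[
q^*(r)=\frac{\alpha T^K}{\ell_0}\,\omega\Big(\frac r{\lambda_0}\Big)\Big(\phi_K+\theta\sum_{j<K}p_j\phi_j\Big)\Big(\frac r{\sqrt T}\Big).
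\]
This is a smooth function of $r^2$. At $t=0$ we have $|q|\le C\alpha$ and $-C\alpha r^2\le\Lambda\le C\alpha$, and each derivative of $\Lambda$ is $O(\alpha)$ for $r\ge1/8$. The constants do not depend on $T$. Moreover $q=q^*(1+O(r))$ for $r\le1/2$.

In the next lemma and its proof, $o(1)$ refers to $T\to0$ and is uniform in $t$ and $p$. The factor $\omega/\ell_0$ is bounded and tends to $1$ locally uniformly in $\xi\ne0$. Hence, at $t=0$,
\begin{equation}
A=\alpha T^K(1+o(1)),\qquad\|q^\perp\|=o(A),\qquad\beta=p+o(1).
\label{Start}
\end{equation}

\begin{lemma}\label{Trap}
Given $K$ and $C_1$, there are $\theta,\sigma>0$ such that the following holds for small $\alpha$ and $T$. Consider a solution with data \eqref{Data} which is smooth in $D\times[0,t']$, where $t'<T$, and satisfies $|q|\le C_1\alpha$. As long as $\max_j|\beta_j|\le1$, we have
\begin{gather}
\alpha\tau^{K+1/8}\le A\le\alpha\tau^{K-1/8},\qquad|\Lambda_r|\le C\alpha r\quad\text{in } D,\label{T1}\\
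\Big|q-\frac A\ell\omega\Big|\le\frac A{4\ell}\omega\quad\text{for } r\le\sigma\sqrt\tau,\qquad q^\perp=o(A)\quad\text{for }\sigma\le|\xi|\le4.\label{T2}
\end{gather}
Furthermore, $\beta_j\,d\beta_j/ds>0$ whenever $|\beta_j|=1$.
\end{lemma}

\bproof We argue by continuity. Assume that
\begin{equation}
\alpha\tau^{K+1}\le A\le\alpha\tau^{K-1/2},\qquad\|q^\perp\|\le A,\qquad\Big|q-\frac A\ell\omega\Big|\le\frac A{2\ell}\omega\ \text{ for } r\le\sigma\sqrt\tau.
\label{Boot}
\end{equation}
These bounds hold strictly at $t=0$, and we will improve them. The constants $C$ below do not depend on $\theta$ and $\sigma$, once $T$ is small enough.

\step1 The potential. Since $|\beta_K|\le1$, we have $\lambda\asymp A\tau/\ell$. Hence $\log(\sqrt\tau/\lambda)=\ell(1+o(1))$ and $\log(1/\lambda)\le C\ell$, and $\ell\to\infty$. The formula for $\dot\lambda$ gives $|\dot\lambda|\le C\lambda/\tau$. Integrating \eqref{qDef} from the origin, we find $r^2+\Lambda^2\asymp r^2+\lambda^2$ and
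\begin{equation}
0\le-\Lambda_r\le C\frac A\ell\,r\log(2+y)\le CAr\quad\text{for } r\le\sigma\sqrt\tau.
\label{T3}
\end{equation}
Continuing the integration with $|q|\le C_1\alpha$, we get $|\Lambda_r|\le C\alpha r$ in $D$. Then \eqref{VDef} yields
\begin{equation}
|V-V_0|\le C+\frac{CA\lambda}{r^2+\lambda^2}\ \text{ for } r\le\sigma\sqrt\tau,\qquad|V|\le C\ \text{ for } r\ge\frac\sigma2\sqrt\tau.
\label{VEst}
\end{equation}

\step2 The self-similar region. We have
\[
\partial_s\tilde q=\Delta\tilde q-\tfrac12\xi\cdot\nabla\tilde q+F,\qquad F=(a-1)\Delta\tilde q-\tau aV\tilde q+F_\chi,
\]
where $F_\chi$ collects the terms containing derivatives of the cut-off. Let $h$ be radial. Recall that $\||\xi|h\|\le C\|h\|_{H^1}$, and that $|h(\xi)|\le C(1+|\log|\xi||)^{1/2}\|h\|_{H^1}$ for $|\xi|\le1$.

On the support of $\tilde q$ we have $|a-1|+|\nabla_\xi a|\le C\tau^{1/2}$. After one integration by parts, the first term of $F$ thus contributes at most $C\tau^{1/2}\|\nabla\tilde q\|\,\|h\|_{H^1}$ to $|\langle F,h\rangle|$. Likewise $F_\chi$ contributes at most $C\alpha e^{-c/\sqrt\tau}\|h\|_{H^1}$. By \eqref{Boot} and \eqref{VEst}, the second term contributes at most
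\[
C\Big[\frac A\ell\int_0^\infty\frac{\omega(y)\,(\ell+|\log y|)^{1/2}}{y(1+y^2)}\,dy+A\sqrt\tau\Big]\|h\|_{H^1}=o(A)\,\|h\|_{H^1}.
\]
Therefore $|\langle F,h\rangle|\le o(1)(A+\|\nabla q^\perp\|)\|h\|_{H^1}$. For $h=\phi_j$ with $j\le K$, a second integration by parts removes the term $\|\nabla q^\perp\|$. Since $\|\nabla q^\perp\|^2\ge(K+1)\|q^\perp\|^2$, we obtain
\begin{equation}
\frac{dc_j}{ds}=-jc_j+o(A),\qquad\frac12\frac d{ds}\|q^\perp\|^2\le-\Big(K+\frac34\Big)\|q^\perp\|^2+o(A^2).
\label{Modes}
\end{equation}
With \eqref{Start}, this gives the bounds on $A$ in \eqref{T1}, and $\|q^\perp\|=o(A)$.

On $\sigma/2\le|\xi|\le8$, the function $q^\perp$ solves a uniformly parabolic equation with bounded coefficients. Its right hand side and initial values are $o(A)$. The local maximum principle gives the second estimate in \eqref{T2}. In particular $q=A(1+O(\theta+\sigma^2)+o(1))$ at $r=\sigma\sqrt\tau$.

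\step3 The inner region. For $r\le\sigma\sqrt\tau$ set
\[
q_\pm=\Big(1\pm\frac15\Big)\frac A\ell\omega\mp NA\frac{r^2}\tau.
\]
We have $(\Delta-V_0)r^2=4y^2/(1+y^2)$ and $\omega+y\omega'\le C\ell y^2/(1+y^2)$. The logarithmic time derivatives of $A$, $\ell$ and $\lambda$ are $O(1/\tau)$, and $A/(\ell\lambda)\le C/\tau$. Hence \eqref{VEst} gives
\[
\pm\big(a^{-1}\partial_t-\Delta+V\big)q_\pm\ge\frac A\tau\,\frac{y^2}{1+y^2}\,\big[4N-C-CN(\sigma^2+o(1))\big].
\]
Fix $N$ large, and then $\sigma$ and $\theta$ small. The right hand side is then non-negative. As $\omega/y^2$ decreases, we also have $NAr^2/\tau\le2N\sigma^2A\omega/\ell$. By \eqref{Data} and Step 2, $q_-\le q\le q_+$ at $t=0$ and at $r=\sigma\sqrt\tau$. All three functions vanish at $r=0$, and $V$ is bounded below. So $q_-\le q\le q_+$ throughout. This proves \eqref{T2} and improves \eqref{Boot}.

\step4 Transversality. For $j<K$, \eqref{Modes} gives $d\beta_j/ds=(K-j)\beta_j+o(1)$. By \eqref{T2}, $\dot\lambda=-\vartheta A/(2\ell)$ with $\frac34\le\vartheta\le\frac54$. Hence
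\[
\log2\cdot\frac{d\beta_K}{ds}=(K+1)\big(1-2^{-\beta_K}\vartheta\big)+o(1),
\]
which has the sign of $\beta_K$ when $|\beta_K|=1$.
\eproof

\noindent{\bf Proof of Proposition \ref{Exist}.} In $D_i$ use the data \eqref{Data} with $(K_i,T_i)$ and a parameter $p^i\in Q_i=[-2,2]^{K_i+1}$. Both profiles vanish near the equator, so they define a smooth map $u_0$. Completing the square in the energy gives $E(u_0)=8\pi+O(\alpha^2)$. We fix $\alpha$ small, then $T_2$ small, and then $T_1$ much smaller.

\step1 A priori bounds. The functions $\tan(\Psi/2)=\pm C\alpha|z|^{\pm1}$ are stationary solutions. By comparison,
\[
-C\alpha/|z|\le\tan(\Psi/2)\le C\alpha|z|.
\]
So $\Psi$ and its derivatives are $O(\alpha)$ where $r\ge1/5$. By \eqref{VDef} and the maximum principle, $|q|\le C_1\alpha$ in $D_i$ as long as the solution is smooth there and $t\le1$. The constants do not depend on $T_1$ and $T_2$. By the local energy inequality and the small energy estimate, we may choose $T_1$ so small that the solution remains uniformly smooth in $D_2$ for $t\le T_1$.

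\step2 The first singularity. For $p=(p^1,p^2)$, let $t^1(p)$ be the first time at which $\max_j|\beta_j|\ge1$ in $D_1$. By Lemma \ref{Trap} we have $|\nabla u|\le C/\lambda$ in $D_1$ until then, so the solution stays smooth. Set
\[
\Xi_1(p)=(T_1-t^1)\,\beta(t^1),
\]
and $\Xi_1(p)=0$ if there is no such time before $T_1$. By transversality, $\Xi_1$ is continuous.

Let $p$ lie in the closed set $Z=\Xi_1^{-1}(0)$. Then $\lambda\to0$ in $D_1$ as $t\to T_1$, while $|\Lambda_r|\le C\alpha r$. Thus $u(T_1)$ is Lipschitz, with $\Psi(O_1)=0$ and $|\tan(\Psi/2)|\le C\alpha|z|$. The last bound persists for the restarted flow, as do the bounds of Step 1 in $D_2$. Gradient estimates at scale $r$ then give $|\Psi_r|\le C\alpha$ in $D_1$. Hence $|\Lambda_r|\le C\alpha r$ there, and no further singularity occurs in $D_1$.

The maps $u(T_1)$, $p\in Z$, are uniformly Lipschitz. They depend continuously on $p$ in $C^0$, because the derivative bounds away from the poles are uniform. The restarted flow therefore depends continuously on $p\in Z$ for as long as it is smooth.

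\step3 The second singularity. Define $\Xi_2$ in the same way, using $D_2$ and $T_2$. It is defined and continuous on $Z$. It is also defined and continuous on $Q_1\times\partial Q_2$, where the exit time is zero by \eqref{Start}. Extend it continuously from the union of these closed sets to $Q_1\times Q_2$. By \eqref{Start}, $\Xi_i\cdot p^i>0$ when $p^i\in\partial Q_i$. So $(\Xi_1,\Xi_2)$ has degree one and vanishes at some $p$.

For this $p$, Lemma \ref{Trap} applies in $D_i$ on all of $[0,T_i)$. Estimates \eqref{Rate}--\eqref{Lip} follow from $\lambda\asymp A\tau/\ell$, \eqref{T1}, \eqref{T2} and \eqref{T3}. At time $T_2$, both $\Psi$ and $\nabla u$ are $O(\alpha)$. Afterwards the flow is smooth, since its energy is small, and $|\Psi|\le C\alpha$ by the maximum principle.

\step4 Proof of \eqref{Profile}. In $D_2$ we have $\phi_1=1-|\xi|^2/4$. Consider the region $4\sqrt\tau\le r\le1/4$, where $|V|\le C$. There $q<0$ at $t=0$. On $r=1/4$ we have $q\le-c\alpha+C\alpha T_2<0$. On $r=4\sqrt\tau$ we have $q\le-A\le-cr^3$, by \eqref{T1} and \eqref{T2}. As $e^{-Ct}r^3$ is a subsolution, $q\le-cr^3$ in the whole region. Thus $\Lambda_r\ge cr^4$ there. Integrating, and using \eqref{Lip} for $r\le4\sqrt\tau$, we obtain \eqref{Profile}.
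\eproof

\section{Rate of convergence after the first singular time}\label{First}

We now fix the example. Let $0<\nu\le1/400$ and let $K\ge1/(2\nu)$ be an integer. Choose $y_0$, then $\kappa>0$, and then $R\ge\max(1,y_0)$ so that, for both $\gamma=\frac14$ and $\gamma=1-\nu$,
\begin{equation}
\begin{gathered}
4\gamma\,\frac{2-(1-\gamma)y^2}{1+y^2}\le-\nu\quad\text{for } y\ge y_0,\qquad9\kappa\le(1+y_0^2)^{-3},\\
C_0\,y^{-4}\le c_1(1+y^2)^{\gamma-1}\quad\text{for } y\ge R,\qquad\text{where } c_1=\kappa\nu/2.
\end{gathered}
\label{Const}
\end{equation}
Let $\eta$ be small enough for Proposition \ref{Sign} with $2R$ in place of $R$, and take $u_0$ from Proposition \ref{Exist}. From now on constants may depend on $u_0$, and $o(1)$ refers to $\eps\to0$.

\begin{proposition}\label{Gap}
For every $t_2\in(T_1,T_2)$ there are $c,C>0$ such that, for small $\eps$,
\[
(\Psi_\eps-\Psi)(\cdot,t_2)\ge c\,\eps^{\frac12+10\nu}f-C\,\frac{\eps^{3/4}}{|z|}\qquad\text{for } |z|\ge\eps^{1/4}.
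\]
\end{proposition}

The proof uses barriers obtained by perturbing $u$. In either hemisphere consider
\[
\tilde\Lambda=\Lambda+d(t)+h(r,t),\qquad\mu=\lambda+d,\qquad y=\frac r\mu,\qquad\bar r=\sqrt{r^2+\mu^2},
\]
where $h$ is smooth and even in $r$. We call $\tilde\Lambda$ \emph{admissible}, with weight $m=m(r,t)\ge0$, if
\[
\max\Big(\frac\lambda2,\eps^{3/4}\Big)\le\mu\le1,\qquad|\dot\mu|\le C,\qquad\frac{|h|}{\bar r^2}+\frac{|h_r|}r\le m,\qquad m\bar r\le\eps^{1/4}.
\]
Set
\[
\cA_\mu h=h_{rr}+\Big(\frac{4\mu^2}{\bar r^2}-1\Big)\frac{h_r}r.
\]

\begin{lemma}\label{Expand}
If $\tilde\Lambda$ is admissible and $t<T_2$, then
\begin{equation}
\cP[\tilde\Lambda]=\frac{\dot d+h_t}a-\cA_\mu h+kd+O\big(|d|+m(\mu+r^2+\eps^{1/4})\big),
\label{Exp}
\end{equation}
where $|k|\le C\mu/\bar r^2$. Moreover, in $D_i$, if $\tau=T_i-t>0$ and $r\le\sigma\sqrt\tau$, then
\begin{equation}
0\le k\le\frac{C_2}\tau\,\frac{\log(2+y)}{1+y^2}.
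\label{kCore}
\end{equation}
\end{lemma}

\bproof Since $\cP[\Lambda]=0$, we only have to expand $\cG$. By \eqref{Lip}, every $x$ between $\Lambda+d$ and $\tilde\Lambda$ satisfies $|x-\mu|\le\frac12r^2+m\bar r^2$, and so $r^2+x^2\asymp\bar r^2$. For such $x$ we have $|\partial_x\cG(x,\Lambda_r)|\le C(1+|x|/\bar r^2)$. It follows that
\[
\cG(\tilde\Lambda,\tilde\Lambda_r)-\cG(\Lambda+d,\Lambda_r)=\frac{4\mu^2}{\bar r^2}\frac{h_r}r+O\big(m(1+m)\mu+m(1+m)^2\bar r^2\big).
\]
This error is of the size allowed in \eqref{Exp}. Next, as $2\Lambda+d=\lambda+\mu+O(r^2)$,
\[
\cG(\Lambda+d,\Lambda_r)-\cG(\Lambda,\Lambda_r)=-kd+O(|d|),\qquad k=-\frac{4(\lambda+\mu)\,r\Lambda_r}{(r^2+\Lambda^2)(r^2+(\Lambda+d)^2)}.
\]
The bounds on $k$ follow from \eqref{Lip}, \eqref{Core} and $\lambda\log(2+r/\lambda)\le C\mu\log(2+y)$.
\eproof

\noindent{\bf The comparison argument.} The first bubble may unwind at scale $\eps$, so $\Psi_\eps$ need not be defined everywhere. We explain once how the comparisons are carried out.

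We have $\|u_\eps(t)-u_0\|_{L^2}^2\le10\pi t$. Interpolation along a meridian gives $|u_\eps-u_0|\le Ct^{1/4}$ on the equator, with a universal $C$. We take $\eta$ small enough that this implies $|\Psi_\eps|<\pi/2$ there for $t\le2T_2$. By the maximum principle, $\psi_\eps\ge0$ in $D_2$ during this time, as long as $\rho>0$ in $D_2$.

Let $t_\eps\in(0,\infty]$ be the first time at which $E_\eps=8\pi-\eta$, and put
\[
U=\{t\le t_\eps\}\cup\{|z|\ge\eps^{9/10}\}.
\]
By Corollary \ref{Size}(c) and \eqref{Bog}, $\liminf t_\eps\ge T_1$. Fix $t_1\in(T_1/2,T_1)$ close to $T_1$. For $t\ge t_1$, the scale $\mu$ of each barrier used in $D_1$ will then be as small as we need.

A profile $\tilde\Lambda$ determines an angle $\tilde\Psi$. All our comparisons have the form $\Psi_\eps>\tilde\Psi$, read at a pole as an inequality between slopes. We write this as $\Lambda_\eps<\tilde\Lambda$ in $D_1$ and as $\Lambda_\eps>\tilde\Lambda$ in $D_2$. It is proved on $U$, together with $\rho>1/2$, by continuity in time.

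Suppose that both inequalities hold in the non-strict sense up to time $t$. In $D_2$ we get $0\le\psi_\eps\le Cr/\mu$, so Corollary \ref{Size}(b) applies. Just before the starting time of a barrier, this bound is supplied by the preceding comparison or by Corollary \ref{Size}(c). In $D_1$ we use Proposition \ref{Sign} with $r_1=2\mu$ if $t\le t_\eps$, and Corollary \ref{Size}(a) otherwise. Thus $\rho\ge3/4$ on $U$ at time $t$, and the comparison can fail only by contact. If $t>t_\eps$, then $\rho=1-o(1)$ on $U$ at time $t$, and \eqref{Bog} gives
\begin{equation}
\psi_\eps\ge\tfrac12\sqrt\eta\qquad\text{in } D_1\cap\{r\ge\eps^{9/10}\}.
\label{Dead}
\end{equation}
In that case there is no contact with $r\le c\mu$, and in particular none at $r=\eps^{9/10}$.

Put $\cD=\frac br(\tilde\Lambda-r\tilde\Lambda_r)$. By \eqref{LamEq}, a first contact point is excluded once we show that, at such a point,
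\begin{equation}
\cP[\tilde\Lambda]+\cD>0\ \text{ in } D_1,\qquad\cP[\tilde\Lambda]+\cD<0\ \text{ in } D_2.
\label{Goal}
\end{equation}
In $D_2$ we only need the size of $\cD$. Corollary \ref{Size}(b) gives
\begin{equation}
|\cD|\le C\eps^2\mu^{-3}\qquad\text{in } D_2.
\label{DSize}
\end{equation}
In $D_1$ we need its sign. The following functions spread the positivity of $\cD$ from the core over the hemisphere:
\[
m_\gamma=\eps^2\mu^{-3}(1+y^2)^{\gamma-1},\qquad h_\gamma=\kappa\,m_\gamma\bar r^2=\kappa\,\eps^2\mu^{-1}(1+y^2)^\gamma.
\]

\begin{lemma}\label{Push}
Let $\gamma\in\{\frac14,1-\nu\}$. Let $\tilde\Lambda$ be admissible in $D_1$, with $d=o(1)$ and $m\ge m_\gamma$, and let $(r,t)$ be a first contact point. If $t>t_\eps$, assume that $\Lambda_\eps\le(1+o(1))\mu(t)$ on $U\cap(\{r\le L\mu(t)\}\times[t-\mu(t)^2,t])$ for each fixed $L$. Then, for small $\eps$, we have at $(r,t)$
\[
\cD-\cA_\mu h_\gamma\ge c_1m_\gamma-C(\mu+\eps^{1/4})\,m.
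\]
\end{lemma}

The extra assumption will hold in each application. It follows from the comparison being proved and, before its starting time, from the preceding one.

\medskip
\bproof We compute
\[
\cA_\mu h_\gamma=4\gamma\kappa\,m_\gamma\,\frac{2-(1-\gamma)y^2}{1+y^2}.
\]
If $y\ge R$, then Corollary \ref{Size}(a) and $|\tilde\Lambda-r\tilde\Lambda_r|\le\mu+C(1+m)r^2$ give
\[
|\cD|\le C_0\eps^2\mu^{-3}y^{-4}+C\eps^2r^{-2}(1+m).
\]
As $\eps^2r^{-2}\le\min(2\mu m_\gamma,\eps^{1/2})$, the assertion follows from \eqref{Const}.

Let $y\le R$. Then $\tilde\Lambda/\mu$ is close to $1$ and $r\tilde\Lambda_r/\mu$ is small. If $t\le t_\eps$, then \eqref{bSign} gives $\cD\ge\eps^2\mu^{-3}(1+y^2)^{-3}$, and we conclude again by \eqref{Const}.

It remains to exclude contacts with $y\le R$ and $t>t_\eps$ along a sequence $\eps\to0$. For these, $\mu\to0$, and $y\ge c$ by \eqref{Dead}. Rescale by $\mu$. By Corollary \ref{Size}(a), a subsequence of $\psi_\eps$ converges to a solution of the flat corotational harmonic map flow on $(0,\infty)\times(-1,0]$. This solution lies above $2\arctan y$ and touches it at time $0$. By the strong maximum principle the two coincide, which contradicts \eqref{Dead}.
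\eproof

The next barrier is used twice. Given functions $d_1(t)$ and $d_2(t)$, set
\begin{equation}
\tilde\Lambda=\Lambda+d_1-d_2r^2+\chi h_{1/4}\ \text{ in } D_1,\qquad\tilde\Lambda=\Lambda+d_2-d_1r^2+\hat h\ \text{ in } D_2,
\label{Global}
\end{equation}
where $d=d_i$ in $D_i$ and $\hat h$ vanishes near $r=1$. Near the equator both formulas read $\tan(\tilde\Psi/2)=\tan(\Psi/2)-d_1/|z|+d_2|z|$, so they fit together smoothly.

\begin{lemma}\label{North}
There is $M_0$ with the following property. Let $d_1=C_3\eps^{3/4}e^{Mt}$ with $C_3\ge1$ and $M\ge M_0$, and let $\dot d_2\le-M_0|d_2|$. Assume either that $d_2=-d_1$, or that $t>T_1$ and $0\le d_2\le\eps^{1/2}$. Then, for small $\eps$, the barrier \eqref{Global} has no first contact point in $D_1$ with $t_1<t<T_2$.
\end{lemma}

\bproof Take $\gamma=1/4$. The barrier is admissible with $m=C(m_\gamma+|d_2|)$, and $m_\gamma\bar r^2\le C\eps^2\mu^{-3/2}\le C\eps^{7/8}$. The terms produced by $\chi$ are therefore $o(d_1)$. The function $h_\gamma$ decreases in $\mu$ and $\dot\lambda\le0$, so $\partial_th_\gamma\ge-CMh_\gamma=-o(d_1)$. Also $\cA_\mu(d_2r^2)=8d_2\mu^2/\bar r^2\ge-8d_1$, and $|d_2|(\mu+\eps^{1/4})\le Cd_1$.

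If $\mu\le T_1-t$, Lemma \ref{Expand} gives $k\ge-C$. Otherwise $\mu\le2d_1$, by \eqref{Rate}. Then $\eps^2\mu^{-3}\to\infty$, and $|k|d_1\le C(1+y^2)^{-1}=o(m_\gamma)$. Lemmas \ref{Expand} and \ref{Push} now yield
\[
\cP[\tilde\Lambda]+\cD\ge\Big(\frac{M_0}4-C\Big)\big(d_1+|d_2|r^2\big)+\big(c_1-C\mu-o(1)\big)m_\gamma.
\]
Here $C$ does not depend on $t_1$, $C_3$ and $M$. The right hand side is positive if $M_0$ is large and $t_1$ is close to $T_1$.

At the single point $(O_1,T_1)$, where $\Lambda$ is not smooth, replace $\Lambda$ by $\lambda(t)+r^2$. This function touches $\Lambda$ from above there, and $\dot\lambda(T_1^-)=0$. The computation changes by $O(1)=o(m_\gamma)$, so the conclusion is the same.
\eproof

\noindent{\bf Proof of Proposition \ref{Gap}.}

\step1 The error of the wrong sign is small. Use \eqref{Global} on $[t_1,t_2]$ with $d_1=-d_2=\eps^{3/4}e^{Mt}$ and $\hat h=0$. The comparison holds at $t_1$ by Corollary \ref{Size}(c). In $D_2$ we have $\mu\ge c(t_2)>0$, so \eqref{Exp} and \eqref{DSize} give
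\[
\cP[\tilde\Lambda]+\cD\le\big(C(t_2)-M/4\big)d_1<0
\]
for large $M$. With Lemma \ref{North}, we conclude that on $U$, for $t_1\le t\le t_2$,
\begin{equation}
\Lambda_\eps\le\Lambda+C\eps^{3/4}\ \text{ in } D_1,\qquad\Lambda_\eps\ge\Lambda-C\eps^{3/4}\ \text{ in } D_2.
\label{OneSide}
\end{equation}

\step2 The penalty shrinks the first bubble. Work in $D_1$. Define $t_b$ by $\lambda(t_b)=\eps^{1/2}$, and put $t_a=t_b-\eps^\nu$. By \eqref{Rate} and the choice of $K$, we have $\tau=T_1-t\ge\eps^\nu$ and $\lambda\asymp\eps^{1/2}$ on $[t_a,t_b]$. In the cylinder $\{r\le\eps^\nu\}\times[t_a,t_b]$ take $\gamma=1-\nu$ and
\[
\tilde\Lambda=\Lambda+d+h_\gamma,\qquad d=\eps^{7/10}-\eps^{\frac12+3\nu}(t-t_a).
\]
Then $|d|\le\eps^{\frac12+4\nu}$, $\mu\asymp\eps^{1/2}$ and $c\,\eps^{\frac12+\nu}\le m_\gamma\le C\eps^{1/2}$. So $\tilde\Lambda$ is admissible with $m=Cm_\gamma$. On $r=\eps^\nu$ we have $h_\gamma\ge c\,\eps^{\frac12+3\nu}$. By \eqref{OneSide}, $\Lambda_\eps<\tilde\Lambda$ on the parabolic boundary. Furthermore, by \eqref{Rate} and \eqref{kCore},
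\[
|\dot d|+|kd|+|d|\le C\eps^{\frac12+3\nu}=o(m_\gamma),\qquad|\partial_th_\gamma|\le C\,\frac{\bar r^2}\tau\,m_\gamma=o(m_\gamma).
\]
Lemmas \ref{Expand} and \ref{Push} give \eqref{Goal}, and so $\Lambda_\eps<\tilde\Lambda$ in the cylinder.

For $r\le\eps^{3\nu}$ we have $h_\gamma\le C\eps^{\frac12+6\nu}$. Hence $\Lambda_\eps\le\Lambda-\frac12\eps^{\frac12+4\nu}$ there at time $t_b$. For $w=\Psi_\eps-\Psi$, this implies
\begin{equation}
w(\cdot,t_b)\ge c\,\eps^{\frac12-2\nu}f\qquad\text{for }\tfrac12\eps^{3\nu}\le|z|\le\eps^{3\nu}.
\label{Seed}
\end{equation}

\step3 Diffusion. Consider the region $|z|\ge\eps^{1/4}$, $t_b\le t\le t_2$. By \eqref{Angle},
\[
w_t-(\Delta_\Sigma-f^{-2})w=\zeta w+ab\,\partial_r\Psi_\eps,\qquad\zeta=\frac2{f^2}\int_0^1\sin^2(\Psi+xw)\,dx\ge0.
\]
By \eqref{OneSide}, $w\ge-C\eps^{3/4}/|z|$. Where $w<0$ we also have $\zeta\le C$. Indeed, all the profiles between $\Lambda$ and $\Lambda_\eps$ are then $O(r^2)$ in $D_1$, as $\lambda\le r^2$, and bounded below by a positive constant in $D_2$. By Corollary \ref{Size}, the last term is $O(\eps^2r^{-4})$ in $D_1$ and $O(\eps^2r)$ in $D_2$. Therefore
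\[
w_t-(\Delta_\Sigma-f^{-2})w\ge-C\eps^{3/4}/|z|.
\]

The function $1/|z|$ is annihilated by $\Delta_\Sigma-f^{-2}$. Also
\[
(\Delta_\Sigma-f^{-2})(fW)=f\,(\Delta_4W-8W),
\]
where $\Delta_4$ is the radial Laplacian of the round four-sphere of radius $1/2$. Let $W$ solve $W_t=\Delta_4W-8W$, with $W(t_b)=c\,\eps^{\frac12-2\nu}$ on the annulus in \eqref{Seed} and $W(t_b)=0$ elsewhere. On $|z|=\eps^{1/4}$ we have $fW\le C\eps^{1-2\nu}/|z|$. The maximum principle gives
\[
w\ge fW-C\eps^{3/4}(1+t)/|z|.
\]
In four dimensions the annulus has volume at least $c\,\eps^{12\nu}$. Since $t_2-t_b\ge t_2-T_1$, the positivity of the heat kernel gives $W(t_2)\ge c\,\eps^{\frac12+10\nu}$. The assertion follows.
\eproof

\noindent{\bf Proof of Theorem \ref{Main2}.} The two estimates follow from Corollary \ref{Size}(c) and Proposition \ref{Gap}, since on the equator $|\Psi|,|\Psi_\eps|<\pi/2$ and $\rho\ge1/2$. We show in the next section that Theorem \ref{Main1} holds for the same $u_0$.
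\eproof

\section{Survival of the second bubble}\label{Second}

In this section $\tau=T_2-t$, and we work in $D_2$ unless stated otherwise. We first show that the error of Proposition \ref{Gap} reaches time $T_2$ with little loss.

\begin{proposition}\label{Survive}
Let $t_3=T_2-\eps^{3/5}$. For small $\eps$, we have $\rho\ge3/4$ in $D_2$ up to time $t_3$, and
\[
\Lambda_\eps(r,t_3)\ge\tfrac14\,\eps^{0.53}+c_*r^5\qquad\text{for } r\le1/4.
\]
\end{proposition}

\bproof The term $kd$ in \eqref{Exp} now has the unfavourable sign, and we remove it by a corrector. In the variable $y$ we have $\cA_1H=\varpi^{-1}(\varpi H')'$ with $\varpi=y^3(1+y^2)^{-2}$. Since $\int_0^\infty\varpi\,dy=\infty$, there is a smooth, even, compactly supported function $S$ with
\[
S\ge C_2\,\frac{\log(2+y)}{1+y^2}-\frac\nu8\quad\text{for } y\ge0,\qquad\int_0^\infty S\varpi\,dy=0.
\]
Then $H'=\varpi^{-1}\int_0^yS\varpi$ defines a smooth, even, compactly supported solution of $\cA_1H=S$.

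Let $t_2\in(T_1,T_2)$ be close to $T_2$. On $[t_2,t_3]$ we use \eqref{Global} with
\[
d_1=C_3\,\eps^{3/4}e^{M_0t},\qquad d_2=\eps^{\frac12+11\nu}\tau^\nu,\qquad\hat h=\frac{d_2}\tau\,\mu^2H(y).
\]
On this interval $d_2\ge\eps^{\frac12+12\nu}\ge\eps^{0.53}$, so $d_1=o(d_2)$. By \eqref{Rate},
\[
\frac{|\dot\mu|}\mu\le\frac C\tau,\qquad\mu+\frac{\mu^2}\tau\le C\tau+o(1),\qquad\frac{d_2\,\mu}\tau\le C\eps^{2/5}.
\]
Hence $\tilde\Lambda$ is admissible in $D_2$, with $m=Cd_2/\tau$ on the support of $\hat h$ and $m=Cd_1$ elsewhere. Also $|\partial_t\hat h|\le Cd_2\mu^2/\tau^2$. For $r\ge\sigma\sqrt\tau$ we have $|k|\le C\mu/\tau$. As $a\le4$, Lemma \ref{Expand} gives
\[
\cP[\tilde\Lambda]\le\frac{d_2}\tau\Big(-\frac\nu4+\frac\nu8+C\tau+o(1)\Big)\le-\frac\nu{16}\,\frac{d_2}\tau,
\]
if $t_2$ is close enough to $T_2$. We fix such a $t_2$, for which in addition $\nu/\tau\ge M_0$ and $|\hat h|\le d_2/4$.

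By \eqref{Rate}, $\tau\le C\mu^{4/9}$. So \eqref{DSize} gives
\[
\frac\tau{d_2}\,|\cD|\le C\eps^2d_2^{-1}\mu^{-23/9}\le C\eps^2d_2^{-32/9}=o(1),
\]
because $0.53\cdot\frac{32}9<2$. This proves \eqref{Goal} in $D_2$. Lemma \ref{North} excludes contacts in $D_1$.

We check the comparison at time $t_2$. In $D_1\cap\{r\le\eps^{1/4}\}$ we have $d_2r^2\le\eps$, so it follows from \eqref{OneSide} if $C_3$ is large. In the rest of $D_1$ we have $\tilde\Psi-\Psi\le2d_2r-d_1/r$. In $D_2$ we have $\tilde\Psi-\Psi\le C(t_2)\,d_2r$. In these two regions it follows from Proposition \ref{Gap}, if $C_3$ is large and $\eps$ is small.

Thus the comparison holds up to $t_3$, and $\Lambda_\eps\ge\Lambda+d_2/2$ in $D_2$. We conclude by \eqref{Profile}.
\eproof

\noindent{\bf Proof of Theorem \ref{Main1}.} Assertion (i) is contained in Proposition \ref{Exist}. For (ii) we use an expanding barrier in $\{r\le1/4\}\times[t_3,T_3]$, which no longer involves $u$. Define $\mu$ by
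\[
\dot\mu=\mu^{0.7},\qquad\mu(t_3)=\eps^{0.54}.
\]
With $\bar r=\sqrt{r^2+\mu^2}$ and a small constant $\kappa'>0$, put
\[
\tilde\Lambda=\mu+\kappa'\big(\mu^{0.58}\,\bar r^{2.1}+\bar r^5\big).
\]
By Young's inequality, $\mu^{0.58}\bar r^{2.1}\le\mu+\bar r^5$. So $\tilde\Lambda\le2\mu+\frac14c_*r^5$ if $\kappa'$ is small, and $\Lambda_\eps>\tilde\Lambda$ at time $t_3$ by Proposition \ref{Survive}. On $r=1/4$, Corollary \ref{Size}(a) bounds $\partial_t\psi_\eps$ independently of $\eps$. Hence there is $T_3\in(T_2,2T_2)$, independent of $\eps$, such that $\Lambda_\eps\ge\frac12c_*r^5>\tilde\Lambda$ on $r=1/4$ for $t_3\le t\le T_3$. By taking $T_3$ close to $T_2$ we also make $\mu$ as small as we wish.

Let $G=\mu^{0.58}\bar r^{0.1}+\bar r^3$, so that $G\ge\mu^{0.68}+\bar r^3$. For $j>2$,
\[
\cA_\mu\bar r^{\,j}=j\big((j-2)r^2+4\mu^2\big)\bar r^{\,j-4}\ge c(j)\,\bar r^{\,j-2}.
\]
As $\mu\le\tilde\Lambda\le1$ and $0\le\tilde\Lambda_r\le C\kappa'rG$, it follows that
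\[
\tilde\Lambda_{rr}-\frac{\tilde\Lambda_r}r+\cG(\tilde\Lambda,\tilde\Lambda_r)\ge\cA_\mu\tilde\Lambda-C\kappa'^2G^2\ge c\kappa'G
\]
for small $\kappa'$. On the other hand,
\[
0\le\partial_t\tilde\Lambda\le C\mu^{0.7}\big(1+(\bar r\mu^{-1/5})^{2.1}\big)\le C\mu^{0.7}\big(1+\bar r^3\mu^{-0.6}\big)\le C\mu^{0.02}G.
\]
As long as the comparison holds, Corollary \ref{Size}(b) applies as before. It keeps $\rho\ge3/4$ in $D_2$, and gives
\[
|\cD|\le C\eps^2\mu^{-3}\le C\eps^2\mu^{-3.68}\,G=o(G),
\]
because $0.54\cdot3.68<2$. Therefore $\cP[\tilde\Lambda]+\cD<0$, if $T_3$ is close to $T_2$ and $\eps$ is small. So $\Lambda_\eps>\tilde\Lambda\ge\mu$ up to time $T_3$.

We have shown that $0\le\psi_\eps\le\pi/2$ for $r\le\mu(t)$, and hence that $u_\eps^3=-\rho\cos\psi_\eps\le0$ there. Since $\mu(t)\ge(0.3\,(t-T_2))^{10/3}$ for $t>T_2$, assertion (ii) follows.
\eproof

\end{document}
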